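\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\EL}{\mathrm{EL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\KC}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\pf}[1][]{\par\noindent\textbf{Proof#1:}\ }
\newcommand{\eop}{\ $\square$\par\medskip}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\ }

\begin{document}
\title{The Selberg property for non-commutative universal lattices of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}
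\maketitle

\begin{abstract}
We prove that for every finitely generated associative ring $F$ the finite groups $\EL_2(F/I)$ are expanders with respect to a fixed finite subset of $\EL_2(F)$. This extends to $d=2$, where property \emph{T} is not available, the expansion results of Kassabov and of Ershov and Jaikin-Zapirain for $\EL_d$, $d\geq 3$. For commutative $k$-generated rings of order prime to $6$ we obtain the optimal bound $c/\sqrt k$ for the Kazhdan constant of the standard generators.

As an application, any two generators of the ring $\Mat_l(\F_q)$, with $q$ prime to $6$, give eight explicit generators of $\SL_{2l}(\F_q)$ whose expansion is bounded below by an absolute constant.
\end{abstract}

{
\renewcommand{\thetheorem}{\arabic{theorem}}
\section*{Introduction}

For a ring $F$, let $\EL_d(F)$ be the group generated by the elementary $d\times d$ matrices over $F$. When $F$ is a polynomial ring or a free associative ring over $\Z$, these groups are called \emph{universal lattices}. Their representations are by now well studied for $d\geq3$. Following the work of Shalom~\cite{Sh}, Kassabov and Nikolov~\cite{KN} proved property $\tau$ for $\SL_d(\Z[x_1,\dots,x_k])$. Kassabov~\cite{Ka} bounded the $\tau$-constant below by $\bigl(800\sqrt d\,(1+(k/d)^{3/2})\bigr)^{-1}$. He also extended the method to non-commutative rings, under a bounded generation hypothesis, and so obtained expanders of unbounded rank. Ershov and Jaikin-Zapirain~\cite{EJ} removed the hypothesis: for $d\geq 3$ and every $k$-generated ring $F$ the group $\EL_d(F)$ has property \emph{T}, with Kazhdan constant at least $c/\sqrt{d+k}$.

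This paper treats the remaining case $d=2$.

\begin{definition}
The Kazhdan constant $\KC(G;S)$ of a group $G$ with respect to a subset $S$ is the infimum of $\sup_{s\in S}\|\pi(s)v-v\|$, taken over all unit vectors $v$ in unitary representations $\pi$ of $G$ without non-zero invariant vectors.
\end{definition}

Finite groups with generating sets of bounded size have expanding Cayley graphs exactly when their Kazhdan constants are bounded away from zero, see~\cite{Lu1}.

For $d=2$ the universal lattices map onto the virtually free group $\SL_2(\Z)$, so they have neither property \emph{T} nor property $\tau$. One can only ask for a spectral gap in the congruence quotients, which is known as the \emph{Selberg property}. It holds over $\Z$ by Selberg's theorem, and over rings of integers in global fields by the work of Gelbart and Jacquet~\cite{GJ} and Drinfeld~\cite{Dr}. Lubotzky~\cite{Lu2} combined the theorems of Selberg and Drinfeld to make all the groups $\SL_2(\F_q)$ into expanders, and Lubotzky and Shomroni~\cite{LS} extended this to their direct powers. In these results the ring is commutative. Our main theorem needs no assumption beyond finite generation.

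\begin{theorem}\label{main}
Let $F$ be a finitely generated associative ring. There exist a finite set $S\subset\EL_2(F)$ and $\epsilon>0$ such that
$$
\KC(\EL_2(F/I);S)\geq\epsilon
$$
for every ideal $I$ of finite index in $F$.
\end{theorem}

Together with~\cite{EJ}, this shows that the groups $\EL_d(F/I)$ are expanders for every $d\geq2$. A basic example is the group ring $\Z[\Phi_k]$ of the free group $\Phi_k$ of rank $k$. The group $\EL_2(\Z[\Phi_k])$ is finitely generated, and by Theorem~\ref{main} it has the Selberg property.

The only arithmetic inputs are the theorems of Selberg and Drinfeld, which handle the subrings with one generator. The step to non-commutative rings uses zero divisors. A relation $nx=0$ produces an abelian subgroup of $\EL_2$ to which a version of the relative property \emph{T} argument of Burger~\cite{Bur}, Shalom~\cite{Sh} and Kassabov~\cite{Ka} applies. We show that a finite ring always has enough accessible zero divisors to account for its non-commutativity. The proof uses compactness, and we do not give a value for $\epsilon$.

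\subsection*{Kazhdan constants over commutative rings.}

For commutative rings of order prime to $6$ we find the exact dependence on the number of generators. Let $S_{2,k}$ be the set used in~\cite{Ka}, taken with $d=2$. It consists of the elementary matrices with off-diagonal entry $\pm1$ or $\pm x_j$.

\begin{theorem}\label{sharp}
There is an absolute constant $c>0$ such that for every finite commutative ring $R$ of order prime to $6$, generated by $x_1,\dots,x_k$ with $k\geq1$,
$$
\KC(\SL_2(R);S_{2,k})\geq c/\sqrt k .
$$
For every $k$ there is such a ring with $\KC(\SL_2(R);S_{2,k})\leq 2/\sqrt k$.
\end{theorem}

Neither of the primes $2$ and $3$ can be allowed here, since then $S_{2,k}$ need not generate $\SL_2(R)$.

\subsection*{Unbounded rank expanders.}

Away from these two primes, the set $S$ in Theorem~\ref{main} can be made explicit for non-commutative rings too.

\begin{theorem}\label{explicit}
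For every $k$ there is $\epsilon_k>0$ with the following property. Let $R$ be a finite ring of order prime to $6$, generated by $x_1,\dots,x_k$. Then the elementary matrices with off-diagonal entries $1$, $x_i$ and $x_ix_j$ $(i<j)$ have Kazhdan constant at least $\epsilon_k$ in $\EL_2(R)$.

In particular, if $q$ is prime to $6$ and $x,y$ are any two generators of the ring $\Mat_l(\F_q)$, then the block matrices
$$
\begin{pmatrix}1&a\\0&1\end{pmatrix},\quad
\begin{pmatrix}1&0\\a&1\end{pmatrix},\qquad a\in\{1,x,y,xy\},
$$
have Kazhdan constant at least $\epsilon_2$ in $\SL_{2l}(\F_q)$.
\end{theorem}

The construction in~\cite{Ka} needs $3\times3$ block matrices. Theorem~\ref{explicit} shows that $2\times 2$ blocks are enough.

\medskip

Section~\ref{outline} proves Theorem~\ref{main}, assuming four lemmas. Three of them concern abelian subgroups and are proved in Section~\ref{relative}. The fourth is proved in Section~\ref{comm}, together with the lower bound in Theorem~\ref{sharp}. Section~\ref{applications} contains the proof of Theorem~\ref{explicit} and the examples showing that Theorem~\ref{sharp} is optimal.

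\subsection*{Notations}

Rings are associative with $1$, subrings contain $1$, and ideals are two-sided unless stated otherwise. For additive subgroups $M,M'$ of a ring, $MM'$ is the additive span of the products. The subring generated by $X$ is $\la X\ra$. The elementary matrices are $e_{12}(a)$ and $e_{21}(a)$, and $E(X)=e_{12}(X)\cup e_{21}(X)$. The element $\sigma=e_{12}(1)e_{21}(-1)e_{12}(1)$ conjugates $e_{12}(a)$ to $e_{21}(-a)$. For units $u,u'$ we have
\begin{equation}\label{h}
\begin{split}
h(u):=\diag(u,u^{-1})&=e_{12}(u)e_{21}(-u^{-1})e_{12}(u)\sigma^{-1},\\
h(u)h(u')h(uu')^{-1}&=\diag(1,u^{-1}u'^{-1}uu').
\end{split}
\end{equation}

We use two standard facts about a finite ring $R$. First, $R$ has stable range one: if $Ra+Rb=R$, then $a+tb$ is a unit for some $t$. In particular, if $R$ is commutative, each element of $\SL_2(R)$ is a product of four elementary matrices. Second, an element which vanishes under all homomorphisms $R\to\F_2$ is a sum of two units. This follows by reducing modulo the radical and applying~\cite{Ze}. A ring generated by units has at most one homomorphism to $\F_2$, so in a finite ring of this kind each element is a sum of at most three units.

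Given a unitary representation $\pi$ and a unit vector $v$, put
$$\delta(X)=\sup_{g\in X}\|\pi(g)v-v\|.$$
Then $\delta(XY)\leq\delta(X)+\delta(Y)$. If $K$ is a finite subgroup and $r$ is the distance from $v$ to the $K$-invariant vectors, then $r\leq\delta(K)\leq2r$. Hence $\delta(K)\leq 2\delta(S)/\KC(K;S)$ for $S\subset K$. We write $a\lesssim b$ if $a\leq Cb$ for an \emph{absolute} constant $C$.
}

\section{Proof of Theorem~\ref{main}}\label{outline}

Lemmas~\ref{span}, \ref{conj} and~\ref{relT} are proved in Section~\ref{relative}, and Lemma~\ref{one} in Section~\ref{comm}. The first three hold for every unitary representation and every unit vector.

\begin{lemma}\label{span}
Let $N$ be a finite abelian group.

a) If $\beta:M\times M'\to N$ is a biadditive map on finite abelian groups whose values generate $N$, then $\delta(N)\lesssim\delta(\beta(M\times M'))$.

b) Let $B$ be a finite commutative ring and let $\beta:B\times B\to N$ be biadditive. If the elements $\beta(u,u)$, $u\in B^\times$, generate $N$, then
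$\delta(N)\lesssim\max_{u\in B^\times}\delta(\Z\,\beta(u,u))$.
\end{lemma}

\begin{lemma}\label{conj}
Let $N$ be an abelian normal subgroup of a finite group $G$. Suppose that $G$ acts on $N$ through a quotient $\bar G$, and that $\KC(\bar G;S)\geq\kappa>0$ for some $S\subset G$. Then $\delta(gzg^{-1})\leq\delta(z)+4\delta(S)/\kappa$ for all $z\in N$ and $g\in G$.
\end{lemma}

\begin{lemma}\label{relT}
Let $M,P$ be additive subgroups of a finite ring $R$, and let $n\in R$ satisfy $nM=0$. Put $N=\la M\ra MPn$. Then $1+\Mat_2(N)$ is a subgroup of $\EL_2(R)$, and
$$
\delta(1+\Mat_2(N))\lesssim\delta\bigl(E((\Z+M)^2)\bigr)+\delta\bigl(E((\Z+M)^2Pn)\bigr).
$$
\end{lemma}

\begin{lemma}\label{one}
Let $B=\la y\ra$ be a finite ring with one generator.

a) $\KC\bigl(\SL_2(B);E(\{1,y,\dots,y^{111}\})\bigr)\gtrsim1$. If $|B|$ is prime to $6$, then also $\KC\bigl(\SL_2(B);E(\{1,y\})\bigr)\gtrsim1$.

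b) Let $W\subset B\otimes_\Z B$ be the subring spanned by the elements $u\otimes u$, $u\in B^\times$. Then $1\otimes B\subset\sum_{i=0}^{111}W(1\otimes y^i)$.

c) In $\Z/m$ every multiple of $120$ is a difference of two squares of units.
\end{lemma}

It suffices to prove the theorem for the free ring $\Z\la x_1,\dots,x_k\ra$, $k\geq1$. We first prove it for $\Z[\Phi_k]$, where $\Phi_k$ is free on $x_1,\dots,x_k$. Below, $F$ is one of these two rings.

Let $S_k=E(X)$, where $X\subset\Phi_k$ consists of $1$, the elements $x_i^{\pm1}$ and $(x_ix_j)^{\pm1}$, and the products $x_{i_1}\cdots x_{i_r}$ with $i_1<\dots<i_r$. This set generates $\EL_2(\Z[\Phi_k])$. Indeed, by~\eqref{h} the group it generates contains each $h(x_i)$, and contains $\diag(1,c)$ for all $c\in[\Phi_k,\Phi_k]$. Conjugating $E(X)$ by products of these elements gives all of $E(\Phi_k)$.

A \emph{marked ring} is a finite ring together with a $k$-tuple of units which generate it. We call a class of marked rings, with $k$ fixed, \emph{uniform} if $\KC(\EL_2(R);S_k)$ is bounded away from zero on the class.

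\step{Step 1. A limit of counterexamples.}
A \emph{bad sequence} consists of finite quotients $\tilde R_i$ of $F$, non-trivial irreducible representations $\pi_i$ of $\EL_2(\tilde R_i)$, and unit vectors $v_i$ such that $\|\pi_i(g)v_i-v_i\|\to0$ for each $g\in\EL_2(F)$. If the theorem fails for $F$, there is a bad sequence. If a class is not uniform, there is one with all $\tilde R_i$ in the class. We may insist on irreducibility because the quadratic form $\sum_{s\in S}\|\pi(s)v-v\|^2$ is additive over direct sums.

Fix a bad sequence. Let $I_i$ be the largest ideal such that $\pi_i$ is trivial on $E(I_i)$, and put $R_i=\tilde R_i/I_i\neq0$. Then $\tau_i(a)=\pi_i(e_{12}(a))$ defines a representation of the additive group of $R_i$.

The representation $\pi_i$ need not factor through $\EL_2(R_i)$, but it does so up to scalars. To see this, let $g=(g_{st})\in\EL_2(\tilde R_i)$ be diagonal modulo $I_i$, with inverse $(g'_{st})$. Since $g'_{11}g_{11}+g'_{12}g_{21}=1$, some $g_{11}+tg'_{12}g_{21}$ is a unit. Three multiplications by elements of $E(I_i)$ therefore make $g$ diagonal. It follows that if $g$ reduces to $\diag(u,u')$, then
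\begin{equation}\label{diag}
\pi_i(g)\tau_i(a)\pi_i(g)^{-1}=\tau_i(uau'^{-1}),
\end{equation}
and similarly for the lower triangular matrices. In particular $\pi_i(g)$ is scalar if $g$ reduces to $1$. So conjugation by $\pi_i$ defines a unitary representation $\rho_i$ of $\EL_2(R_i)$ on the space of operators, with the Hilbert--Schmidt norm. (This device comes from Serre's proof of property \emph{T} for central extensions.) Let $w_i$ be the orthogonal projection onto the line through $v_i$.

Choose a non-principal ultrafilter $\omega$ and form the ultraproducts $R=\prod_\omega R_i$ and $G=\prod_\omega\EL_2(R_i)$. Define subgroups
\begin{align*}
H&=\{(g_i)\in G\mid \lim\nolimits_\omega\|\rho_i(g_i)w_i-w_i\|=0\},\\
\Lambda&=\{(a_i)\in R\mid \lim\nolimits_\omega\|\tau_i(a_i)v_i-v_i\|=0\}.
\end{align*}
Then $E(\Lambda)\subset H$, and $\Lambda$ contains the image of $F$.

A subset is \emph{internal} if it is an ultraproduct of subsets. For elements and internal sets, the notations $MM'$ and $\la X\ra$, and terms such as generated, power, nilpotent, radical and minimal ideal, are understood \emph{coordinatewise}. We say \emph{abstract} when we mean the usual notion, and we drop the index $i$. If an internal set lies in $H$ or in $\Lambda$, the convergence is uniform on it, as one sees by taking the worst element in each coordinate. Thus the estimates in the four lemmas turn into inclusions. We note three consequences.

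\begin{itemize}
\item[(H1)] If $\diag(u,u')\in H$, then $u\Lambda u'^{-1}=\Lambda$.
\item[(H2)] If $z\in\Lambda$, then $\la1\ra z\subset\Lambda$.
\item[(H3)] Let $M$ be the additive group generated by an internal subset of $\Lambda$. If $e_{12}(M)\subset H$, then $M\subset\Lambda$.
\end{itemize}
The first follows from~\eqref{diag}. For the second, Lemma~\ref{one}a gives $h(u)\in H$ for all $u\in\la1\ra^\times$. Hence $u^2z\in\Lambda$, and Lemma~\ref{one}c applies. For the third, split $v=\sum v_\xi$ according to the characters $\xi$ of $M$. The average of $|(\tau(a)v,v)|^2$ over $M$ equals $\sum\|v_\xi\|^4$ and tends to $1$. So $\|v_\xi\|\to1$ for some $\xi$. By (H2), $\xi$ is uniformly close to $1$ on the cyclic group spanned by any of the given generators. Hence $\xi$ is trivial.

\step{Step 2. A ring inside $\Lambda$.}
We have no direct reason for $\Lambda$ to be closed under multiplication. We construct a subring of it which is closed under all the operations we need.

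\begin{lemma}\label{units}
Let $\cD\subset\Lambda$ be an abstract subring. The group abstractly generated by the groups $\la y\ra^\times$, $y\in\cD$, is contained in $\Lambda$.
\end{lemma}
\pf
Let $y\in\cD$ and $B=\la y\ra$. By Lemma~\ref{one}a, $h(u)\in H$ for all $u\in B^\times$. Let $B\otimes B$ act on $R$ by $(a\otimes b)z=azb$, and suppose that $z\cD\subset\Lambda$. By (H1), (H2) and Lemma~\ref{span}b, we have $W\cdot(zy^i)\subset\Lambda$ for $0\leq i\leq111$. Since $u\otimes1=(u\otimes u)(1\otimes u^{-1})$, Lemma~\ref{one}b gives $uz\in\Lambda$ for all $u\in B^\times$. Applying this to every element of $z\cD$, we get $uz\cD\subset\Lambda$. Now start from $z=1$ and iterate.\eop

By Lemma~\ref{units} and Zorn's lemma there is a subgroup $\cU\leq R^\times$ which contains $\la y\ra^\times$ for all $y$ in the image of $F$, and which is maximal among the subgroups contained in $\Lambda$. Put
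$$
\cA=\{a\in R\mid zaz'\in\Lambda\text{ for all }z,z'\in R\text{ such that }z\,\cU z'\subset\Lambda\}.
$$

\begin{lemma}\label{closure}
Let $M,P$ be internal additive subgroups contained in $\cA$.

a) $\cA$ is an abstract subring contained in $\Lambda$, and $\cA^\times=\cU$.

b) $MP\subset\cA$.

c) If $y\in\cA$, then $\la y\ra\subset\cA$.

d) If $\diag(c,1)\in H$, then $c\in\cU$.

e) If $u_1,\dots,u_r\in\cU$ and the coordinates of the marked ring $B=\la u_1,\dots,u_r\ra$ belong to a uniform class, then $B\subset\cA$.

f) Let $n\in\cA$. If $nM=0$, then $\la M\ra Pn\subset\cA$. If $Mn=0$, then $nP\la M\ra\subset\cA$.
\end{lemma}
\pf
a) Clearly $\cA$ is an additive group with $\cU\subset\cA\subset\Lambda$. Let $a,b\in\cA$ and $z\,\cU z'\subset\Lambda$. For $u\in\cU$ we have $(zu)\,\cU z'\subset\Lambda$, so $zubz'\in\Lambda$. Thus $z\,\cU(bz')\subset\Lambda$, and $zabz'\in\Lambda$. The last claim holds by the maximality of $\cU$.

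b) Apply Lemma~\ref{span}a to the maps $(a,b)\mapsto zabz'$.

c) Lemma~\ref{units} for $\cD=\cA$ and maximality give $\la y\ra^\times\subset\cU$. A homomorphism $\la y\ra\to\F_2$ is determined by the image of $y$. So every element of $\la y\ra$ is the sum of two units and one of $0,1,y,1+y$.

d) These elements $c$ form a group $C$. It is normalized by $\cU$, because $h(\cU)\subset H$. By (H1) the group $C\,\cU$ lies in $\Lambda$, so it equals $\cU$.

e) Let $y\in\cU$. Conjugation by $\diag(1,y)$ carries $\EL_2(B)$ to the group generated by $e_{12}(By)$ and $e_{21}(y^{-1}B)$, and it carries $S_r$ into $E(\cU)\subset H$. By uniformity, this whole group lies in $H$.

Taking $y=1$ and using~\eqref{h} and d), we get $[B^\times,B^\times]\subset\cU$. The group $\Gamma$ generated by the $u_j$ is contained in $[B^\times,B^\times]\la u_1\ra^\times\cdots\la u_r\ra^\times$, hence in $\cU$. As $\Gamma y$ spans $By$, (H3) gives $By\subset\Lambda$ for every $y\in\cU$.

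For $b\in B^\times$ the elements $h(b)$, $h(y)$ and $h(by)$ lie in $H$. So $b^{-1}y^{-1}by\in\cU$ by~\eqref{h} and d). Thus $B^\times$ normalizes $\cU$, and $B^\times\cU$ is a group inside $\Lambda$. Hence $B^\times\subset\cU$. Finally, each element of $B$ is a sum of at most three units.

f) Let $nM=0$ and $N=\la M\ra MPn$. By b), c) and Lemma~\ref{relT}, we have $1+\Mat_2(N)\subset H$. By d), $1+N\subset\cU$. Hence $\la M\ra Pn=Pn+N\subset\cA$. The second claim follows in the same way from Lemma~\ref{relT} for the opposite ring.\eop

All our contradictions will come from the next lemma.

\begin{lemma}\label{ideal}
Assume that $F=\Z[\Phi_k]$, or that $\Lambda=R$.

a) Let $I$ be an internal ideal which either has square zero or is a simple direct factor of $R$. If $e_{12}(I)\subset H$, then $\tau(I)$ consists of scalars.

b) $\Lambda$ contains no non-zero internal ideal.
\end{lemma}
\pf
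a) We first find an internal normal subgroup $N$ of $G$ with $e_{12}(I)\subset N\subset H$.

If $I=\Mat_l(\F_q)$ is a direct factor, take $N=\EL_2(I)$. A bounded number of elementary operations reduces any element of $N$ to $\diag(c,1)$ with $\det c=1$. Unless $(l,q)=(2,2)$, which gives a single finite group, $c$ is a commutator in $\GL_l(\F_q)$ by~\cite{Th}. So by~\eqref{h} the elements of $N$ are products of boundedly many elements of $E(I)$.

If $I^2=0$, take
$$N=\{1+X\mid X\in\Mat_2(I),\ \mathrm{tr}\,X\in[R,I]\},$$
where $[R,I]$ is the span of the ring commutators. This group is normalized by $G$. Conjugating $e_{21}(a)$ by $e_{12}(r)$ shows that $\diag(1+ra,1-ar)\in H$ for $a\in I$ and $r\in\{1,x_1,\dots,x_k\}$. Hence $\diag(1+[x_j,a],1)\in H$. The identity $[rr',a]=[r,r'a]+[r',ar]$ gives $[R,I]=\sum_j[x_j,I]$, so $N\subset H$.

The average of $w$ over $\rho(N)$ is a self-adjoint operator close to $w$. Its top eigenvalue is therefore simple, with an eigenvector $v'$ close to $v$. So the preimage $\tilde N$ of $N$ in $\EL_2(\tilde R)$ acts on $v'$ by a character $\chi$. By assumption $\EL_2(\tilde R)$ has a generating set, namely $S_k$ or $E(\tilde R)$, which almost fixes $v$. For $s$ in this set, $\pi(s)v'$ is an eigenvector of $\tilde N$ not orthogonal to $v'$. Hence $s$ preserves $\chi$. Since $\pi$ is irreducible, $\tilde N$ acts by $\chi$ on the whole space.

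b) Otherwise $\Lambda$ contains a minimal ideal $I$, and a minimal ideal is of one of the two kinds in a). Then $\tau(I)$ is a group of scalars close to $1$, so it is trivial. This contradicts the choice of the ideals $I_i$.\eop

\step{Step 3. Idempotent and nilpotent elements.}
In Steps 3 and 4 we take $F=\Z[\Phi_k]$, so that $x_1,\dots,x_k\in\cU$.

\begin{lemma}\label{idem}
Every idempotent $e\in\cA$ is central in $R$.
\end{lemma}
\pf
Put $f=1-e$ and $L=\sum_j\la x_j\ra\subset\cA$. By parts b) and f) of Lemma~\ref{closure}, the ring $\cA$ contains
$$
Q=\la fL\ra e,\qquad M=eLQ,\qquad Q'=f\la Le\ra,\qquad M'=Q'Lf .
$$
The ring $R$ is spanned by words in the elements of $eL$ and $fL$. Cutting such a word before each letter from $eL$ gives $Re=Q\la M\ra$. Symmetrically, $fR=\la M'\ra Q'$.

Since $fM=0$, Lemma~\ref{closure}f gives $P:=\la M\ra eLf\subset\cA$. Since $P=eP$ and $M'e=0$, it also gives $P\la M'\ra\subset\cA$. Therefore the ideal
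$$ReLfR=Q\cdot P\la M'\ra\cdot Q'$$
lies in $\cA$. By Lemma~\ref{ideal}b, $eLf=0$. Exchanging $e$ and $f$ gives $fLe=0$. So $e$ commutes with $L$.\eop

Call a unit $1+x$ \emph{unipotent} if $x$ is nilpotent.

\begin{lemma}\label{nil}
For all $r\geq1$ and $s\geq0$, the class of rings marked by $r$ commuting units followed by $s$ unipotent units is uniform.
\end{lemma}
\pf
We use induction on $s$. Take a bad sequence in the class. The class is closed under quotients, so it contains the rings $R_i$. If $s=0$, then $R=\la x_1\ra\cdots\la x_r\ra\subset\cA$, contrary to Lemma~\ref{ideal}b.

Let $s>0$. Let $1+x$ be the last generator, and let $A$ be the subring generated by the others. By induction and Lemma~\ref{closure}e, $A\subset\cA$. We have $R=A\la xA\ra=\la Ax\ra A$. So Lemma~\ref{closure}f shows that for $n\in\cA$
\begin{equation}\label{onesided}
nx=0\ \Longrightarrow\ Rn\subset\cA,\qquad\quad xn=0\ \Longrightarrow\ nR\subset\cA.
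\end{equation}
Let $n$ be the last non-zero term of $1,x,x^2,\dots$, and choose a minimal left ideal $V_0\subset Rn$. Choose $m\in V_0\setminus\{0\}$ with $xm=0$, and then a minimal right ideal $V\subset mR$. By~\eqref{onesided}, used twice, $V\subset\cA$. If $J$ is the radical of $R$, then $Jm=0$, and so $JV=VJ=0$.

Suppose that $V\not\subset J$. Then $V=eR$ for an idempotent $e\in V$. By Lemma~\ref{idem}, $V$ is a two-sided ideal, contrary to Lemma~\ref{ideal}b. This case always occurs if the rings $\tilde R_i$ are semisimple. We have thus proved that the semisimple members of the class form a uniform class.

Now suppose that $V\subset J$, and put $I=RV$. Then $JI=IJ=0$ and $I^2=0$. The group $G$ acts on its abelian normal subgroup $G\cap(1+\Mat_2(I))$ through $\EL_2(R/J)$. By the semisimple case and Lemma~\ref{conj}, all conjugates of $e_{12}(V)$ lie in $H$. In particular $e_{12}(uV)=e_{12}(uVu)\subset H$ for every unit $u$. Each element of $R$ is a sum of at most three units, so Lemma~\ref{span}a gives $e_{12}(I)\subset H$.

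By Lemma~\ref{ideal}a, $\tau(I)$ consists of scalars. As $V\subset\Lambda$, the group $\tau(V)$ is trivial. By~\eqref{diag} so is each $\tau(uV)$, and hence so is $\tau(I)$. This contradicts Lemma~\ref{ideal}b.\eop

\step{Step 4. All marked rings.}
Take any bad sequence for $F=\Z[\Phi_k]$. We shall find new generators of $R$, inside $\cU$, to which Lemma~\ref{nil} applies. The argument is modelled on the proof of Jacobson's commutativity theorem.

The set $\cN$ of nilpotent elements of $\cA$ is an abstract ideal of $\cA$. Indeed, let $z,z'\in\cN$ and $a\in\cA$. The idempotent power $e$ of $za$ lies in $\cA$, so it is central. The element $ez$ is both invertible and nilpotent in $eR$, so $e=0$. Thus $za\in\cN$, and likewise $az\in\cN$. Next, the idempotent power of $z+z'$ has the form $e=(z+z')a$ with $a\in\cA$. Then $eza=e-ez'a$ is both nilpotent and invertible in $eR$, so again $e=0$. It follows that $\cN$ meets every internal additive subgroup of $\cA$ in an internal subgroup.

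Call a unit of a finite ring \emph{semisimple} if, for each prime $p$, its component in the $p$-primary part of the ring has order prime to $p$. Every unit $u$ is the product of a semisimple unit and a unipotent unit, both in $\la u\ra$.

\medskip\noindent
\textbf{Claim:} If $\theta\in\cU$ is semisimple and $x\in\cA$, then $\theta x\theta^{-1}-x\in\cN$.

\medskip
\pf[ of the Claim]
The ring $B=\la\theta\ra$ is a product of Galois rings $K$, that is, of finite quotients of unramified extensions of the rings $\Z_p$. Its idempotents are central, so $BxB$ is the sum of the groups $KxK$. The ring $K\otimes K$ is a product of copies of $K$, indexed by the automorphisms of $K$. Hence $BxB$ is spanned by elements $c$ with $cB=Bc$.

For such a $c$, the set $D=B\la c\ra$ is a subring contained in $\cA$. All its idempotents are central. So $D$ modulo its radical is a product of division rings, and these are commutative by Wedderburn's theorem. Thus $\theta c\theta^{-1}-c$ lies in the internal subgroup $\cN\cap BxB$. The claim follows by summing.\eop

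We now construct commuting semisimple units $\theta_1,\dots,\theta_k\in\cU$ with $\theta_j-x_j\in\cN$. Suppose that $\theta_1,\dots,\theta_{j-1}$ have been found. Let $T$ be the group and $B\subset\cA$ the ring which they generate. On each $p$-primary part of $R$, the group $T$ acts by conjugation through a group of order prime to $p$. Averaging gives $x'\in Bx_jB$ which commutes with $T$, such that $x'-x_j$ is an integer combination of the elements $tx_jt^{-1}-x_j$, $t\in T$. By the Claim, $x'-x_j\in\cN$. So $x'$ is a unit, and we let $\theta_j$ be its semisimple part.

The ring $R$ is generated by the $k$ commuting units $\theta_j$ and the $k$ unipotent units $\theta_j^{-1}x_j$. Lemmas~\ref{nil} and~\ref{closure}e give $R\subset\cA$, contrary to Lemma~\ref{ideal}b. Hence, for each $k$, \emph{the class of all marked rings is uniform}.

\step{Step 5. The free ring.}
Let $F=\Z\la x_1,\dots,x_k\ra$ and $\wp(y)=y^2-y$. Let $F_0$ be the subring generated by $\wp(F)$. We show that $F_0$ has finite index in $F$, using commutator identities in the style of Herstein~\cite{He}.

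Considering $\wp(-y)-\wp(y)$ and $\wp(y+z)$, we see that $F_0$ contains $2F$ and all $yz+zy$. Hence it contains $[F,F]$. For $s\in F_0$, the identities
$$[a,s]b=[a,sb]-s[a,b],\qquad c[a,s]b=[c,[a,s]b]+[a,s]bc$$
show that $F_0$ contains the ideal generated by $2$ and $[F,F_0]$. Modulo this ideal $yz+zy$ is central, so $[y^2,z]=[y,yz+zy]=0$. Since $\wp(y)$ is central as well, the quotient is commutative. In this quotient
$$\wp(as)=\wp(a)\wp(s)+a\wp(s)+s\wp(a).$$
Taking $s=\wp(y)$, we see that $F_0$ contains all multiples of $y^4+y$. The ring $\F_2[x_1,\dots,x_k]/(x_1^4+x_1,\dots,x_k^4+x_k)$ is finite, so $F_0$ has finite index.

A subring of finite index in a finitely generated ring is finitely generated~\cite{Le}. So $F_0$ is generated by finitely many elements $\wp(y)$.

Suppose that $F$ has a bad sequence. The image of $\wp(y)$ in $R$ is a sum of two units of $\la y\ra$, and these belong to $\cU$. Thus finitely many elements of $\cU$ generate a subring $B$ whose coordinates contain the images of $F_0$. By Step 4 and Lemma~\ref{closure}e, $B\subset\Lambda$. The ring $R$ is the union of finitely many translates of $B$ by elements of $F$, so $\Lambda=R$. This contradicts Lemma~\ref{ideal}b and proves Theorem~\ref{main}.\eop

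\section{Relative property \emph{T} for abelian subgroups}\label{relative}

Let $N$ be a finite abelian subgroup of a group with a unitary representation $\pi$. Split the unit vector as $v=\sum v_\xi$ over the characters $\xi\in\widehat N$, and put $\phi(\xi)=\|v_\xi\|$. Let $\mu$ be the probability measure $\phi^2$ on $\widehat N$. For a subgroup $K\leq N$ we have
\begin{equation}\label{mu}
\delta(K)^2/4\leq\mu\{\xi\mid\xi|_K\neq1\}\leq\delta(K)^2 .
\end{equation}
If $g$ normalizes $N$, then $\pi(g)$ permutes the isotypic components, so in $\ell^2(\widehat N)$
\begin{equation}\label{phi}
\|g\phi-\phi\|\leq\delta(g).
\end{equation}
The next lemma follows from~\eqref{mu} by a union bound and by averaging.

\begin{lemma}\label{random}
a) If $N$ is generated by subgroups $K_j$, then $\delta(N)^2\leq4\sum_j\delta(K_j)^2$.

b) Let $K$ be a random subgroup of $N$. If every non-trivial character of $N$ is non-trivial on $K$ with probability at least $\eta$, then $\delta(N)^2\leq4\eta^{-1}\max\delta(K)^2$.
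\end{lemma}

From now on we write characters additively.

\medskip
\pf[ of Lemma~\ref{span}]
a) A non-zero biadditive map is non-zero on at least a quarter of all pairs. The set of values of $\beta$ is closed under integer multiples. So Lemma~\ref{random}b applies to the cyclic group generated by a random value.

b) Let $\xi\neq0$ be a character and put $f(u)=\xi(\beta(u,u))$. By Lemma~\ref{random}b it suffices to show that $f(u)\neq0$ with probability $\gtrsim1$ for a uniform $u\in B^\times$.

A non-zero polynomial map of degree at most $d$ on a finite abelian group is non-zero on a proportion at least $2^{-d}$ of the group. This follows by induction, on taking a non-zero difference. Now consider a map of degree at most $2$ on a finite local ring with residue field $\F_q$, and suppose that it is non-zero at some unit. Then it is non-zero on at least $1/24$ of the units. For $q\geq8$ this holds because $1/4-1/q\geq1/8$. For $q\leq7$, restrict the map to one coset of the maximal ideal.

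Write $B$ as a product of local rings, and let $u,u'$ be independent uniform units. Let $u^i$ and $u^{ij}$ be obtained from $u$ by replacing the indicated coordinates with those of $u'$. For $i\neq j$ the difference
$$f(u)-f(u^i)-f(u^j)+f(u^{ij})$$
depends only on $u_i,u_i',u_j,u_j'$. If it is not identically zero, then it is non-zero with probability at least $24^{-4}$, by the local case applied to each variable in turn. Then $f(u)\neq0$ with probability at least $24^{-4}/4$.

If all these differences vanish, then $f(u)-f(u^i)$ depends only on $u_i,u_i'$, and the same argument applies to it. If these vanish too, then $f$ is a non-zero constant on $B^\times$.\eop

\pf[ of Lemma~\ref{conj}]
The space $\ell^2(\widehat N)$ is a representation of $\bar G$. So~\eqref{phi} gives $\|g\phi-\phi\|\leq2\delta(S)/\kappa$ for all $g\in G$. Let $D$ be multiplication by the function on $\widehat N$ which records the eigenvalues of $\pi(z)-1$. Then $\|D\|\leq2$, while $\delta(z)=\|D\phi\|$ and $\delta(gzg^{-1})=\|Dg^{-1}\phi\|$.\eop

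The following lemma is a form of the valuation argument of~\cite{Bur,Sh,Ka}. It uses whole subgroups in place of generators, so its constant does not depend on their number.

\begin{lemma}\label{descent}
Let $K_1,K_2$ be finite groups which normalize $N$. Let $\nu:\widehat N\setminus\{0\}\to\{0,1,\dots,\infty\}$ be a function, and let $\Omega_0\subset\widehat N$. Suppose that for every non-zero $\xi\notin\Omega_0$ there is $j\in\{1,2\}$ such that $\nu(g\xi)<\nu(\xi)$ for at least $3/5$ of the elements $g\in K_j$. Then
$$\delta(N)\lesssim\mu(\Omega_0)^{1/2}+\delta(K_1)+\delta(K_2).$$
\end{lemma}
\pf
Let $\Omega_j$ be the set of $\xi\neq0$ which satisfy the condition for $K_j$. It occupies at most $2/5$ of each $K_j$-orbit. To see this, apply the condition to a point of $\Omega_j$ in the orbit at which $\nu$ is smallest.

Let $\phi_0$ be the restriction of $\phi$ to $\widehat N\setminus\{0\}$. By~\eqref{phi} it is within $\delta(K_j)$ of its average over $K_j$. Hence $\mu(\Omega_j)^{1/2}\leq\sqrt{2/5}\,\|\phi_0\|+\delta(K_j)$, and
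$$
\|\phi_0\|^2\leq\mu(\Omega_0)+\sum_{j=1}^2\Bigl(\sqrt{2/5}\,\|\phi_0\|+\delta(K_j)\Bigr)^2 .
$$
Since $2\cdot\frac25<1$ and $\delta(N)\leq2\|\phi_0\|$, the lemma follows.\eop

\pf[ of Lemma~\ref{relT}]
Put $L=\Z+M$ and $N_j=L^jMPn$, so that $N=\bigcup N_j$. We have $NM=0$ and $N^2=0$. Thus $1+\Mat_2(N)$ is isomorphic to the additive group $\Mat_2(N)$. For $t\in M$ and $z\in Rn$ we have $zt=0$, and so
$$
e_{12}(t)e_{21}(z)e_{12}(-t)e_{21}(-z)=\diag(1+tz,1).
$$
This shows that $1+\Mat_2(N)\subset\EL_2(R)$. Together with Lemma~\ref{span}a, it also gives the required bound for $\delta(1+\Mat_2(N_1))$.

Let $\nu(\xi)$ be the least $j$ such that $\xi$ is non-zero on $\Mat_2(N_j)$. We apply Lemma~\ref{descent} with $K_1=e_{12}(L^2)$, $K_2=e_{21}(L^2)$ and $\Omega_0=\{\nu\leq1\}$. Multiplication by $K_1$ or $K_2$ on the right preserves each $\Mat_2(N_j)$. So in computing $\nu$ we may replace conjugation by left multiplication.

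Let $\nu(\xi)=m\geq2$. By symmetry, assume that $\xi$ is non-zero on the first row of $\Mat_2(N_m)$. For $t\in L^2$ let $\xi_t$ be the restriction of $X\mapsto\xi(e_{12}(t)X)$ to $\Mat_2(N_{m-1})$. Since $\xi_0=0$, the map $t\mapsto\xi_t$ is additive. As $N_m=L^2N_{m-2}$, some $\xi_t$ is non-zero on $\Mat_2(N_{m-2})$. As $N_m=LN_{m-1}$, some $\xi_{t'}$ with $t'\in L$ is non-zero, and this one vanishes on $\Mat_2(N_{m-2})$. So the image of $t\mapsto\xi_t$ has at least three elements. Hence $\nu$ decreases for at least $2/3$ of all $t$.\eop

For Theorem~\ref{sharp} we need the analogue for the adjoint module.

\begin{lemma}\label{adjoint}
Let $R$ be a finite commutative ring of order prime to $6$, generated by an additive subgroup $L\ni1$. If $n\in R$ and $n^2=0$, then
$\delta(E(nR))\lesssim\delta(E(L))+\delta(E(\Z n))$.
\end{lemma}
\pf
Let $N$ be the kernel of $\SL_2(R)\to\SL_2(R/nR)$, identified with the additive group of traceless matrices over $nR$. A character of $N$ is a triple $(\alpha,\beta,\gamma)$ of characters of $nR$, which correspond to the upper, diagonal and lower entries. Composing with conjugation by $e_{12}(t)$ replaces $\gamma$ by
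$$\gamma_t(z)=\gamma(z)+\beta(tz)-\alpha(t^2z).$$
Let $\nu$ be the least $j$ such that $\alpha$ or $\gamma$ is non-zero on $L^jn$, where $L^0=\Z$. Put $\nu=\infty$ if $\alpha=\gamma=0$. We apply Lemma~\ref{descent} with $K_1=e_{12}(L)$, $K_2=e_{21}(L)$ and $\Omega_0=\{\nu=0\}$. Note that a proper subgroup of any subgroup of $R$ has index at least $5$.

If $\nu=\infty$, then $\beta\neq0$, and $\gamma_t\neq0$ for at least $4/5$ of all $t\in L$. Let $1\leq\nu=m<\infty$, and assume by symmetry that $\alpha$ is non-zero on $L^mn$. For $s\in\Z\cdot1$ and $z\in L^{m-1}n$ we have
$$\gamma_{t+s}(z)=\gamma_t(z)+s\bigl(\beta(z)-2\alpha(tz)\bigr).$$
The bracket is a non-constant affine function of $t\in L$, with values in the dual of $L^{m-1}n$. So it is non-zero for at least $4/5$ of all $t$. For each such $t$, the character $\gamma_{t+s}$ is non-zero on $L^{m-1}n$ for at least $4/5$ of all $s$. Hence $\nu$ decreases with probability at least $16/25>3/5$.\eop

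\section{Uniform spectral gap for $\SL_2$ over commutative rings}\label{comm}

\pf[ of Lemma~\ref{one}, parts b) and c)]
b) Call $u\in B$ \emph{good} if $u$ and $u^2-u+1$ are units. For a good $u$, the elements $a=u\otimes u$ and $b=(u^2-u+1)\otimes(u^2-u+1)$ lie in $W$. The element $X=1\otimes u$ satisfies the monic quartic equation
$$(X^2-X+1)(X^2-aX+a^2)=bX^2 .$$
In $\F_q$ with $q\geq5$, more than half of the elements are good, so each element is a difference of two good ones. In $\F_2$, $\F_3$ and $\F_4$ the element $1$ is good and $y^7-y$ vanishes. Being good is a condition on the residue fields. Hence $y^7-y=u-u'$ in $B$, with $u$ and $u'$ good. So the ring $W[1\otimes u,1\otimes u',1\otimes y]$ is generated by $4\cdot4\cdot7=112$ elements as a $W$-module. By the Cayley--Hamilton theorem, $1\otimes y$ is a root of a monic polynomial of degree $112$ over $W$.

c) Let $a$ be a multiple of $120$, and work in $\Z_p$. If $p\leq5$, then $1+a$ is the square of a unit. If $p\geq7$, choose a unit $u$ with $u^2\not\equiv\pm a \pmod p$ and use $4a=(u+a/u)^2-(u-a/u)^2$.\eop

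We now state the two arithmetic results that we use. Selberg's theorem implies that
$$\KC\bigl(\SL_2(\Z/m);E(\{1\})\bigr)\gtrsim1\quad\text{for all }m,$$
see~\cite[\S4.4]{Lu1}. Conjugating by the elements $h(u)$, $u\in(\Z/m)^\times$, and using Lemma~\ref{one}c, we deduce that in any finite ring
\begin{equation}\label{mult}
\delta(E(\Z z))\lesssim\delta(E(\{1,z\})).
\end{equation}

\begin{theorem}[Drinfeld~\cite{Dr}, see also~\cite{Mo}]\label{drinfeld}
Let $X$ be the Bruhat--Tits tree of $\SL_2(\F_p((1/t)))$, and let $\Gamma(f)$ be a principal congruence subgroup of $\Gamma=\SL_2(\F_p[t])$. Give each vertex of $\Gamma(f)\backslash X$ a weight equal to the inverse of the order of its stabilizer. In $\ell^2(\Gamma(f)\backslash X)$, the adjacency operator has norm at most $2\sqrt p$ on the orthogonal complement of the functions which are constant on each of the two types of vertices.
\end{theorem}

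This is the Ramanujan conjecture for cusp forms on $\GL_2$ over $\F_p(t)$, together with the fact that the continuous spectrum is tempered.

For a finite commutative ring $R$, call a non-trivial irreducible representation of $\SL_2(R)$ \emph{primitive} if it does not factor through $\SL_2(R/I)$ for any ideal $I\neq0$. Every non-trivial irreducible representation comes from a primitive one over a quotient ring. In a primitive representation,
\begin{equation}\label{prim}
\delta(E(I\cup\{1\}))\gtrsim1\quad\text{for every ideal }I\neq0 .
\end{equation}
Indeed, we may take $I$ minimal, so that it is a direct factor or has square zero. In both cases the elements of the congruence subgroup of level $I$ are words of bounded length in $E(I\cup\{1\})$. This subgroup is normal and acts non-trivially, so it has no invariant vectors.

\medskip
\pf[ of Lemma~\ref{one}a]
Let $T=\{1,y,\dots,y^{111}\}$, or $T=\{1,y\}$ if $|B|$ is prime to $6$. Since $|T|$ is bounded, it suffices to prove that $\epsilon:=\delta(E(T))\gtrsim1$ in a primitive representation $\pi$. As in~\cite{Lu2}, Selberg's theorem serves to make Drinfeld's theorem uniform in $p$.

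\emph{Case 1: $pB=0$ for a prime $p$.} Then $B=\F_p[t]/(f)$, and $\pi$ is a representation of $\Gamma/\Gamma(f)$. A fundamental domain for $\Gamma$ on $X$ is a ray $o_0,o_1,\dots$, see~\cite[II.1.6]{Se}. The stabilizer of $o_0$ is $\Gamma_0=\SL_2(\F_p)$. For $j\geq1$ the stabilizer $\Gamma_j$ consists of the upper triangular matrices whose corner entry has degree at most $j$. The group $\Gamma_0\cap\Gamma_1$ has index $p+1$ in $\Gamma_0$ and index $p$ in $\Gamma_1$. For $j\geq1$, $\Gamma_j$ has index $p$ in $\Gamma_{j+1}$.

Let $v_j$ be the projection of $v$ to the $\Gamma_j$-invariant vectors. For a finite sequence of real numbers $c_j$, let $\psi$ be the $\Gamma$-equivariant vector-valued function on $X$ with $\psi(o_j)=c_j|\Gamma_j|^{1/2}v_j$. Its coordinates are functions on $\Gamma(f)\backslash X$ orthogonal to all $\Gamma$-invariant functions. Up to a common factor, the squared norm of $\psi$ and its adjacency form are
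$$\sum_j\frac{\|\psi(o_j)\|^2}{|\Gamma_j|}\qquad\text{and}\qquad
2\,\mathrm{Re}\sum_j\frac{(\psi(o_j),\psi(o_{j+1}))}{|\Gamma_j\cap\Gamma_{j+1}|}.$$
So Theorem~\ref{drinfeld} gives
$$
\sqrt{p+1}\,c_0c_1\mathrm{Re}(v_0,v_1)+\sum_{j\geq1}c_jc_{j+1}\mathrm{Re}(v_j,v_{j+1})\leq\sum_j c_j^2 .
$$
By Selberg's theorem and~\eqref{mult}, $\|v_j-v\|\lesssim\epsilon$ for $j\leq3$ with the larger $T$, and for $j\leq1$ with the smaller one. With the larger $T$ take $(c_j)=(5,6,4,2)$. Since $30\sqrt3+24+8>81$, we get $\epsilon\gtrsim1$. With the smaller $T$ take $(c_j)=(1,1)$, and use $\sqrt{p+1}\geq\sqrt6>2$.

\emph{Case 2: $|B|$ is a power of $p$, and $pB\neq0$.} Let $W_0\subset B$ be the subring spanned by the squares of units. We claim that $B=\sum_{z\in T}W_0z$. For the larger $T$ this follows from Lemma~\ref{one}b by multiplying the two tensor factors. If $p\geq5$, then $W_0=B$. Indeed, $W_0$ contains each idempotent $e$, since $3e=(1+e)^2-1$. In a local factor we use $4(a+s)=(a+s+1)^2-(a+s-1)^2$, with $s\in\Z$ chosen so that $a+s\pm1$ are units.

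Let $n$ be the last non-zero power of $p$ in $B$. The congruence subgroup of level $nB$ is abelian, and $\SL_2(B)$ acts on it through $\SL_2(B/pB)$. By Case~1, Lemma~\ref{conj} and~\eqref{mult}, we have $\delta(E(\Z u^2nz))\lesssim\epsilon$ for all $u\in B^\times$ and $z\in T$. Lemma~\ref{span}b now gives $\delta(E(nB))\lesssim\epsilon$, and we apply~\eqref{prim}.

\emph{Case 3: general $B$.} Let $eB$ be a non-zero primary part of $B$, where $e\in\Z\cdot1$ is an idempotent. By~\eqref{mult}, $\delta(E(eT))\lesssim\epsilon$. The previous cases, applied to $\SL_2(eB)$, give $\delta(E(eB))\lesssim\epsilon$. Again we apply~\eqref{prim}.\eop

This completes the proof of Theorem~\ref{main}. The difficult case of Theorem~\ref{sharp} is a product of many small fields, where there are no nilpotent elements to work with. We handle it by passing to an abelian subgroup of a different characteristic.

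\begin{lemma}\label{phase}
Let $p\geq5$ be a prime, and let $\chi:\F_p\to\overline{\F}_3^{\,\times}$ be a non-trivial additive character. Let $\xi:\F_p^r\to\overline\F_3$ be a non-zero function. If $Q$ is a uniformly random polynomial function on $\F_p^r$ of degree at most $p$, then
$$\sum_x\xi(x)\chi(Q(x))\neq0$$
with probability at least $\prod_{j=1}^r(1-p^{-j})\geq3/4$.
\end{lemma}
\pf
We use induction on $r$, the case $r=0$ being clear. After restricting to an affine subspace, we may assume that the support of $\xi$ affinely spans $\F_p^r$. Write $x=(y,t)$ with $t\in\F_p$, and $Q=\sum_{j=0}^{p-1}Q_j(y)t^j$. The $Q_j$ are independent and uniform of degree at most $p-j$. The sum equals $\sum_y\xi'(y)\chi(Q_0(y))$, where
$$\xi'(y)=\sum_t\xi(y,t)\,\chi\bigl(Q(y,t)-Q_0(y)\bigr)$$
is independent of $Q_0$.

The projection of the support contains $r$ affinely independent points $y_i$. Each $Q_j$ includes a uniform affine part. So the functions $t\mapsto Q(y_i,t)-Q_0(y_i)$ are independent, and uniform among the functions which vanish at $0$. Each $\xi'(y_i)$ therefore vanishes with probability at most $1/p$, independently of the others. Thus $\xi'\neq0$ with probability at least $1-p^{-r}$, and the induction hypothesis applies to $\xi'$.\eop

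\pf[ of the lower bound in Theorem~\ref{sharp}]
Put
$$\epsilon^2=\sum_{j=1}^k\ \sum_{s\in E(\{1,x_j\})}\|\pi(s)v-v\|^2\leq4k\,\delta(S_{2,k})^2 .$$
This quadratic form is additive over direct sums. So it suffices to show that $\epsilon\gtrsim1$ when $\pi$ is primitive. Call a set $X\subset R$ \emph{small} if $\delta(E(X))\lesssim\epsilon$. By~\eqref{prim}, it is enough to find a small non-zero ideal.

We use the following operations a bounded number of times. If $a$ is small, then $\la a\ra$ is small by Lemma~\ref{one}a. Sums of two small elements are small. So are their products, because $ab$ is an integer multiple of $(a+b)^2-(a-b)^2$. By Lemma~\ref{span}a, the product of two small additive subgroups is small. Finally, $L=\sum_j\la x_j\ra$ is small by Lemmas~\ref{one}a and~\ref{random}a.

If some $\la x_j\ra$ contains $n\neq0$ with $n^2=0$, then $nR$ is small by Lemma~\ref{adjoint}. Otherwise each $\la x_j\ra$ is a product of finite fields, and hence so is $R$. Let $\F_q$ be a largest factor of $R$, where $q=p^m$.

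For each maximal prime power $\ell^a$ dividing $m$, some $\la x_j\ra$ contains an element whose image in this factor has degree $\ell^a$ over $\F_p$. The sum $\theta\in L$ of these elements generates the factor. Let $e$ be the primitive idempotent of $\la\theta\ra$ which is non-zero on the factor. Then $e\la\theta\ra$ is a small copy of $\F_q$. By the maximality of $q$, the ring $eR$ is the algebra of all $\F_q$-valued functions on a set $Y$. The $x_j$ embed $Y$ in $\F_q^k\cong\F_p^{mk}$.

Let $L_0\subset eR$ be the space of restrictions to $Y$ of the affine functions $\F_p^{mk}\to\F_p$. Each of them is a trace $a+a^p+\dots+a^{p^{m-1}}\in\la a\ra$ with $a\in\F_qL$. So $L_0$ is small. Put $d=(p-1)/2$. The space $L_0^d$ is spanned by the small elements $a^d$, $a\in L_0$. A non-zero character of $L_0^d$, evaluated at $a^d$, is a non-zero polynomial of degree $d<p/2$ in $a$. So it is non-zero for at least half of all $a$. By Lemma~\ref{random}b, $L_0^d$ is small. Hence $L_0^p\subset(L_0^d)^3$ is small.

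Let $g\in\SL_2(\Z)$ have order $3$, and consider the abelian group
$$N=\{g^{f}\mid f:Y\to\F_3\}\subset\SL_2(\F_p)^Y\subset\SL_2(R).$$
For $Q\in L_0^p$, let $K_Q$ consist of the $g^f$ with $f$ constant on the fibres of $Q$. Then $K_Q\subset\SL_2(e\la Q\ra)$, so $\delta(K_Q)\lesssim\epsilon$. A character of $N$ is a function $\xi:Y\to\F_3$. If it vanishes on $K_Q$, then its sum over each fibre of $Q$ is zero, and so $\sum\xi(x)\chi(Q(x))=0$. Lemmas~\ref{phase} and~\ref{random}b now give $\delta(N)\lesssim\epsilon$.

Fix $y\in Y$, with indicator function $1_y$. The quotient of $\SL_2(\Z)$ by the normal closure of $g$ is cyclic of order $4$. So $e_{12}(4)$ is a fixed product of conjugates of $g^{\pm1}$. Replacing $g$ by $g^{1_y}\in N$ in this product shows that $4\cdot1_y$ is small. Hence the non-zero ideal $1_yR=\F_q\cdot(4\cdot1_y)$ is small.\eop

\section{Applications}\label{applications}

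\subsection{Unbounded rank expanders}

\pf[ of Theorem~\ref{explicit}]
Let $T$ be the set of elements $1$, $x_i$ and $x_ix_j$ $(i<j)$. By Lemma~\ref{one}a, for every $a\in R$ we have
$$\delta(E(\{a^2,a/2\}))\lesssim\delta(E(\{1,a\})).$$
Put $a\circ b=ab+ba=(a+b)^2-a^2-b^2$. Then $\delta(E(\{a\circ b\}))\lesssim\delta(E(\{1,a,b\}))$. We have
$$x_jx_i=x_i\circ x_j-x_ix_j,\qquad 2abc=a\circ(bc)-b\circ(ca)+c\circ(ab).$$
By induction on the length, each word $\gamma$ in the $x_i$ satisfies $\delta(E(\{\gamma\}))\leq C_\gamma\,\delta(E(T))$, with $C_\gamma$ independent of $R$. Let $S$ be the finite set given by Theorem~\ref{main} for the free ring on $k$ generators. Then $\delta(S)\leq C_k\,\delta(E(T))$, which proves the first claim. The second is the case $R=\Mat_l(\F_q)$, where $\EL_2(R)=\SL_{2l}(\F_q)$.\eop

\subsection{Optimality of Theorem~\ref{sharp}}

Let $R=\F_5[x_1,\dots,x_k]/(x_1,\dots,x_k)^2$. Setting all variables except $x_j$ equal to zero maps $\SL_2(R)$ onto $G_j=\SL_2(\F_5[x_j]/(x_j^2))$. The space of functions with sum zero on $G_j/\SL_2(\F_5)$ has no invariant vectors, and it contains a unit vector $v_j$ fixed by $\SL_2(\F_5)$. Each element of $S_{2,k}$ moves at most one of the $v_j$. So it moves the unit vector $k^{-1/2}(v_1,\dots,v_k)$ by at most $2/\sqrt k$. This proves the upper bound in Theorem~\ref{sharp}.

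Now let $p=2$ or $3$, and let $R$ be the ring of all functions $\F_p^k\to\F_p$, generated by the coordinates. The group $\SL_2(\F_p)$ maps onto $\F_p$, so $\SL_2(R)$ maps onto the additive group of $R$, which has dimension $p^k$. The image of $S_{2,k}$ spans a subspace of dimension $k+1$. Hence $S_{2,k}$ does not generate $\SL_2(R)$ when $k\geq2$.

We do not know the true order of $\epsilon_k$ in Theorem~\ref{explicit}. It would be interesting to decide whether $\epsilon_k\geq c/k$.

\end{document}
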